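\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Separate}{\textsc{Separate}}
\newcommand{\Split}{\textsc{Split}}
\newcommand{\Divide}{\textsc{Divide}}
\newcommand{\Opt}{\mathrm{Opt}}
\title{Envy-Free Cake Cutting in Logarithmically Many Rounds,\\ with Tight Bounds on Every Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many \emph{rounds} of questions are needed to divide a cake among $n$ agents without envy. A round is a batch of Robertson--Webb queries asked simultaneously. Known protocols, including the recent ones with polynomially many queries, are highly sequential. We give a randomized protocol that finds a complete, exactly envy-free allocation with $O(\log n)$ rounds and polynomially many queries in expectation. We also prove that $\Omega(\log n)$ rounds are necessary for every protocol whose number of queries is bounded by any function of $n$.

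These bounds are one case of a classification. Suppose that envy is forbidden only between neighbors in a connected graph $G$. Then the optimal number of rounds is $\Theta(\rho(G))$, where $\rho(G)$ is the largest depth to which $G$ can be repeatedly split into two connected parts. In particular, a class of graphs admits constant-round protocols exactly when its graphs have no long paths. If a small fraction of the cake may be discarded, constantly many rounds suffice even on the complete graph. All the results also hold for chores.
\end{abstract}

\section{Introduction}

In the cake-cutting problem, $n$ agents share the interval $[0,1]$, and each agent values its parts in her own way. An allocation is \emph{envy-free} if nobody prefers another agent's bundle to her own. A protocol has to find such an allocation by asking the agents to evaluate intervals and to mark intervals of a given value \cite{RW98}. The first protocol with a bounded number of queries, due to Aziz and Mackenzie \cite{AM16}, needed a tower of exponentials.

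One response was to place the agents on a social graph and forbid envy only between neighbors \cite{AKP17,BQZ17}. Ghalme, Huang, Machino and Rathi \cite{GHMR22} found such \emph{locally envy-free} allocations with $n^{O(n)}$ queries on trees, and with polynomially many queries on trees of depth two. They asked about trees of constant depth, cycles, bipartite graphs and treewidth. Their broader aim was to learn where the difficulty of envy-freeness lies and how it depends on the graph.

In 2026 the number of queries was brought down to a polynomial for the complete graph, and hence for every graph \cite{MS26,FH26,Aziz26}. These bounds say nothing about the role of the graph. They also leave open how much \emph{interaction} is needed. Each iteration of these protocols may retire only one agent, or settle only one pair of agents, and it cannot start until the previous iteration has ended. In contrast, a proportional allocation can be found from a single questionnaire, in which every agent cuts the cake into $n$ parts of equal value to her. As far as we know, neither a sublinear upper bound nor a growing lower bound was known for the number of rounds of a bounded envy-free protocol.

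We settle this question for randomized protocols, up to a constant factor and for every graph.

\subsection{Our Results and Techniques}

The answer is given by the \emph{splitting depth} $\rho(G)$. This is the largest $r$ such that $G$ can be split into two connected parts, each of these again into two, and so on for $r$ levels (Definition~\ref{def:rho}). It never exceeds $\log_2 n$.

\begin{itemize}
\item \emph{A protocol with $O(\rho(G))$ rounds.} Its core is an eight-round procedure that returns an envy-free partial allocation together with a division of the agents into two camps. Every agent is so far ahead of the opposite camp that it could take all the remaining cake without making her envious.

For each pair of agents, the procedure measures how much the two disagree. It gives them an advantage over each other that is a large multiple of this amount, and it leaves over only a much smaller multiple of the largest disagreement. Since the advantage runs in both directions, we are free to choose who divides the remainder. On the complete graph we choose the smaller camp, so the number of agents halves at each step.

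\item \emph{A matching lower bound.} We arrange the agents in a binary hierarchy, with much finer disagreements at each deeper level. A new cut on the border between two groups is made by at most one of them. The other group cannot predict its value accurately enough to divide its own share evenly, so it must cut again later. This delay passes down the whole hierarchy. The argument applies however many queries are allowed, as long as their number is bounded.

\item \emph{Consequences.} Complete graphs, paths and cycles need $\Theta(\log n)$ rounds, while $O(d)$ rounds suffice on trees of depth $d$. Thus long paths are an obstacle, and small treewidth does not help. On any graph, all but an $\eps$ fraction of the cake can be allocated without envy in a constant number of rounds. The logarithmic cost comes entirely from allocating the last crumbs.
\end{itemize}

We do not improve the best known query bounds. Our protocol uses $O(n^{41}\log n)$ expected queries, an exponent we have not tried to optimize.

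\subsection{Related Literature}

Brams and Taylor \cite{BT95} introduced the use of irrevocable advantages, or \emph{dominations}, which we also rely on. The bound of \cite{AM16} was later reduced to a single exponential by Ye and Bai \cite{YB26}; see also the elementary protocol of Psomas \cite{Psomas26}. Mackenzie and Suzuki \cite{MS26} achieved $\widetilde O(n^{30})$ expected queries, and Farhadi and Hajiaghayi \cite{FH26} achieved $O(n^{12}\log n)$ for both cake and chores. Aziz \cite{Aziz26} gave a deterministic protocol with $O(n^6\log n)$ queries, and reports a later note of Mackenzie and Suzuki with $\widetilde O(n^5)$ expected queries. The lower bound of $\Omega(n^2)$ queries is due to Procaccia \cite{Pro09} and was extended to randomized protocols in \cite{FH26}. For graphs, Bei et al.\ \cite{BSW20} gave a bounded protocol for the weaker notion of local proportionality.

Limited interaction has been studied for proportional division by Br\^anzei, Paparas and Recker \cite{BPR20}, whose notion of a round we use. Related models are simultaneous cake cutting \cite{BBKP14} and the communication model of Br\^anzei and Nisan \cite{BN19}.

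Our eight-round procedure is closest to the repair procedure of \cite{MS26}, as refined in \cite{FH26}. Those papers compute subsidies in the manner of Halpern and Shah \cite{HS19}, separate competing assignments by random perturbations, and pay the subsidies in cake with errors proportional to the agents' disagreement. Exact corrections from a random starting point appear in \cite{MS26}, and cells of maximum determinant in \cite{FH26}. We use all of these ideas, as well as the isolation argument of \cite{MVV87}, fractional rounding as in \cite{AG21}, and a sample-compression bound \cite{LW86}. What is new in the procedure is that all payments are made simultaneously and use up almost the whole cake, so that a single call produces mutual domination between two camps. The resulting recursion, the lower bound and the classification are also new.

\section{The Setting}

The agents are the vertices of a graph $G$ on $[n]$. Agent $i$ has a nonatomic probability measure $v_i$ on the cake $[0,1]$. We assume that $n\ge2$ and that $G$ is connected, since otherwise one component can take the whole cake.

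\subsection{Preliminaries}

\paragraph{Allocations.} A \emph{piece} is a finite union of intervals, and we ignore finite sets of points. A \emph{partial allocation} of a piece $R$ gives the agents disjoint pieces $A_i\subseteq R$, called bundles. The rest of $R$ is the \emph{residue}. The allocation is \emph{complete} if the residue is empty.

\begin{definition}[Local envy-freeness]
An allocation is \emph{locally envy-free} on $G$ if $v_i(A_i)\ge v_i(A_j)$ whenever $i$ and $j$ are adjacent. It is \emph{envy-free} if this holds for all $i$ and $j$.
\end{definition}

In a partial allocation with residue $Z$, agent $i$ \emph{dominates} agent $j$ if $v_i(A_i)-v_i(A_j)\ge v_i(Z)$.

\begin{definition}[Queries and rounds]
The query $\mathtt{eval}_i(x,y)$ returns $v_i([x,y])$. The query $\mathtt{cut}_i(x,\tau)$ returns the smallest $y\ge x$ with $v_i([x,y])=\tau$, if there is one. A \emph{round} is a finite list of queries that depends only on the protocol's random choices and on the answers from earlier rounds.
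\end{definition}

Computation is free, and protocols may draw uniform real numbers. An endpoint of the output that has not occurred in a query or an answer is charged as one query.

\paragraph{The graph parameter.} A nonempty set of agents is \emph{connected} if it induces a connected subgraph of $G$.

\begin{definition}[Splitting depth]\label{def:rho}
For a connected set $S$, let $\rho(S)=0$ if $|S|=1$, and otherwise let
\[
\rho(S)=1+\max_{S_0,S_1}\ \min\{\rho(S_0),\rho(S_1)\},
\]
where $S_0,S_1$ range over disjoint connected subsets of $S$. Let $\rho(G)=\rho([n])$.
\end{definition}

By definition, $\rho$ is monotone under inclusion. Two disjoint connected subsets of $S$ can be extended to a partition of $S$ into two connected sets, by adding adjacent vertices one at a time. So the maximum is attained by a partition.

\paragraph{Recorded points.} To \emph{record} a point $x$ for a set of agents is to ask each of them $\mathtt{eval}(0,x)$. The value of a piece with recorded endpoints is then known. We may treat such a piece as a single interval by concatenating its components. The recorded values show in which component a requested cut falls, so one query on the concatenation costs one query on the cake.

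\paragraph{Two standard facts.}

\begin{fact}[Barycentric spanners \cite{AK08}]\label{fact:spanner}
Every finite family of vectors in $\mathbb R^k$ has a subfamily of at most $k$ vectors, called a \emph{spanner}, such that every member of the family is a linear combination of the spanner with coefficients in $[-1,1]$.
\end{fact}

To see this, take a basis of the span whose determinant is largest in absolute value, and apply Cramer's rule.

\begin{fact}[Erd\H os \cite{Erd45}]\label{fact:lo}
Let $|a_1|,\dots,|a_s|\ge a>0$, and let $\xi_1,\dots,\xi_s$ be independent uniform bits. Then $\sum_t\xi_ta_t$ lies in any given half-open interval of length $a$ with probability at most $s^{-1/2}$.
\end{fact}

\section{Main Results}

Our protocol is developed in Sections~\ref{sec:separate} and~\ref{sec:graphs}.

\begin{theorem}\label{thm:upper}
For every connected graph $G$ there is a randomized protocol that, on every profile of valuations, returns a complete locally envy-free allocation with probability one. In expectation it uses at most $12\rho(G)$ rounds and $n^{O(1)}$ queries.
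\end{theorem}

In Section~\ref{sec:lower} we show that no number of queries can replace these rounds.

\begin{theorem}\label{thm:lower}
For every connected graph $G$, integer $Q$ and $\beta>0$, there is a distribution over profiles, all with piecewise constant densities in $[1/2,3/2]$, with the following property. Every protocol has probability at most $\beta$ of returning a complete locally envy-free allocation with at most $Q$ queries and fewer than $(\rho(G)-2)/4$ rounds.
\end{theorem}

Call a protocol \emph{bounded} if it succeeds with probability one and its expected number of queries is bounded by a function of $n$. Take $Q$ large and $\beta$ small, and apply Markov's inequality to the number of queries. It follows that the worst-case expected number of rounds of a bounded protocol is at least $(\rho(G)-2)/4$. One round is trivially necessary. Since the complete graph has splitting depth $\lfloor\log_2n\rfloor$, we obtain the following.

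\begin{corollary}
On every connected graph $G$, the optimal expected number of rounds of a bounded protocol is $\Theta(\rho(G))$. For envy-free cake cutting among $n$ agents it is $\Theta(\log n)$.
\end{corollary}

The lower bound disappears if a little cake may be discarded.

\begin{theorem}\label{thm:waste}
For every $\eps\in(0,1]$, an envy-free partial allocation whose residue is worth at most $\eps$ to every agent can be found with at most $12$ rounds and $\mathrm{poly}(n,1/\eps)$ queries in expectation.
\end{theorem}

All three theorems also hold for \emph{chores}, where $v_i$ is a cost and agent $i$ requires $v_i(A_i)\le v_i(A_j)$. Section~\ref{sec:special} evaluates $\rho$ on particular graphs.

\section{Mutual Domination in Eight Rounds}\label{sec:separate}

This section constructs the procedure $\Separate(S,R,\eps)$, which does not use the graph.

\begin{lemma}\label{lem:separate}
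Let $S$ be a set of $k\ge2$ agents and let $\eps\in(0,1]$. Let $R$ be a piece with recorded endpoints such that $v_i(R)>0$ for all $i\in S$. The procedure $\Separate(S,R,\eps)$ uses at most eight rounds and $\mathrm{poly}(k,1/\eps)$ queries, and reports failure with probability at most $3/10$. Otherwise it returns an envy-free partial allocation of $R$ among $S$ with recorded endpoints, and a partition of $S$ into two nonempty camps, such that
\begin{enumerate}[label=(\roman*),nosep]
\item the residue $Z$ satisfies $v_i(Z)\le\eps\,v_i(R)$ for all $i\in S$, and
\item every agent dominates every agent of the other camp.
\end{enumerate}
\end{lemma}

\paragraph{Overview of \Separate.} Two agents may disagree by an arbitrarily small amount, so errors cannot be measured on a fixed scale. We cut $R$ into many small cells and set aside those on which the agents disagree most. Let $h_{ij}$ be the largest disagreement between $i$ and $j$ on the rest. From the cells set aside we form random bundles. With suitable monetary subsidies, these bundles give $i$ and $j$ an advantage of $Kh_{ij}$ over each other, where $K$ is a large polynomial. The rest of the cake serves as the money. Paying with it causes an error of much less than $Kh_{ij}$ for the pair $i,j$, and leaves a residue much smaller than $K\max h_{ij}$.

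We write $S=[k]$, regard $R$ as an interval, and rescale so that $v_i(R)=1$. For a piece $X$, let $\vec v(X)=(v_1(X),\dots,v_k(X))$. With a sufficiently large absolute integer constant $c$, set
\begin{gather*}
m=ck^4\lceil\log_2(2/\eps)\rceil,\qquad \Gamma=2k^2m,\qquad \Delta=4k^2\Gamma,\qquad K=6k^2\Delta,\\
s=(10k^5K)^2,\qquad N=8k^4s\lceil1/\eps\rceil .
\end{gather*}

\subsection{Measuring disagreement}

\paragraph{Step 1 (rounds 1 and 2).} Every agent marks points that divide $R$ into $N$ parts of equal value to her, and all marks are recorded. They divide $R$ into at most $kN$ intervals, called \emph{blocks}. Each block is worth at most $1/N$ to every agent.

Suppose that agent $a$ values block $b$ positively. Her \emph{mark at position} $t\in[0,1]$ is the point of $b$ that she returns when asked to cut off a fraction $t$ of her value of $b$, starting from its left end. If $t$ is uniform, we call this her \emph{random mark} in $b$. For $x\in b$, let $b[x]$ be the part of $b$ to the left of $x$.

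\paragraph{Step 2 (rounds 3 and 4).} In every block, each agent who values the block positively makes $m$ independent random marks. These \emph{test marks} are recorded. They divide each block into at most $2km$ intervals, called \emph{cells}.

\paragraph{Step 3 (no queries).} Identify each cell with its vector $\vec v$. Repeat the following $ks$ times: choose a spanner of the remaining cells and remove it. Call a block \emph{heavy} if one of its cells was removed, and \emph{light} otherwise. Let $H$ be the union of the heavy blocks and $L$ the union of the light blocks.

At most $k^2s$ blocks are heavy, so $v_i(H)\le k^2s/N\le1/2$. Define
\[
w_i=\frac{v_i}{v_i(L)},\qquad f_{ij}=w_i-w_j,\qquad h_{ij}=\max_{\text{cells }C\subseteq L}|f_{ij}(C)|,\qquad h=\max_{i,j}h_{ij}.
\]
The rescaled valuation $w_i$ expresses the same preferences as $v_i$, and $w_i\le2v_i$. Thus every block has $w_i$-value at most $2/N$, and $h\le2/N$. The numbers $h_{ij}$ are symmetric and satisfy the triangle inequality. Moreover $f_{ij}(L)=0$, and $f_{ij}(X)$ is a linear function of $\vec v(X)$.

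A cell of $L$ that attains $h_{ij}$ was present at every removal. So Fact~\ref{fact:spanner} gives, whenever $h_{ij}>0$,
\begin{equation}\label{eq:evidence}
\text{each of the $ks$ removed spanners contains a cell $C$ with } |f_{ij}(C)|\ge h_{ij}/k .
\end{equation}

Call a point $x$ of a light block $b$ \emph{tame} if $|f_{ij}(b[x])|\le\Gamma h_{ij}$ for all $i,j$. Note that $|f_{ij}(b)|\le2km\,h_{ij}\le\Gamma h_{ij}$. The next claim says that later cuts will rarely reveal much more disagreement than the test marks did.

\begin{claim}\label{claim:tame}
Let $\gamma=1/(60k^2)$. With probability at least $9/10$, the test marks have the following property. For every light block $b$ and every agent $a$ with $v_a(b)>0$, a new random mark of $a$ in $b$ is tame with probability at least $1-\gamma$.
\end{claim}

\begin{proof}
Fix any block $b$ and an agent $a$ with $v_a(b)>0$. Let $x_1,\dots,x_m$ be her test marks in $b$. For $I\subseteq[m]$ with $|I|\le k$, let $P_I$ be the set of linear combinations of the vectors $\vec v(b[x_t])$, $t\in I$, with coefficients in $[-1,1]$. Call $I$ \emph{misleading} if $P_I$ contains all $m$ vectors $\vec v(b[x_t])$, but contains $\vec v(b[x])$ for a new random mark $x$ with probability less than $1-\gamma$.

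Conditioning on the marks in $I$ shows that $I$ is misleading with probability at most $(1-\gamma)^{m-k}$. So the probability that a misleading set exists for some $b$ and $a$ is at most
\[
k^2N(m+1)^ke^{-\gamma(m-k)}.
\]
Put $\lambda=\lceil\log_2(2/\eps)\rceil$. Then $\gamma(m-k)\ge ck^2\lambda/120$, while $\log\bigl(k^2N(m+1)^k\bigr)=O(k\log(ck)+k\lambda)$. Hence the probability is at most $1/10$ if $c$ is large enough.

Suppose that no set is misleading, and let $b$ be light. By Fact~\ref{fact:spanner}, some $P_I$ contains all $m$ vectors. It therefore contains $\vec v(b[x])$ with probability at least $1-\gamma$. Each $b[x_t]$ is a union of at most $2km$ cells of $L$. So in that event $|f_{ij}(b[x])|\le k\cdot2km\,h_{ij}=\Gamma h_{ij}$ for all $i,j$.
\end{proof}

\subsection{Allocating the heavy blocks}

\paragraph{Step 4 (no queries).} Divide the removed spanners into $k$ groups of $s$ spanners each. For $z\in[k]$, form a piece $W_z$ by including each cell of group $z$ independently with probability $1/2$. Let $\Opt(z,i)$ be the maximum of $\sum_lw_l(W_{\pi(l)})$ over permutations $\pi$ with $\pi(i)=z$. Report failure unless
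\begin{equation}\label{eq:isolation}
|\Opt(z,i)-\Opt(z,j)|\ge kKh_{ij}\qquad\text{for all }z,i,j .
\end{equation}
Choose a permutation $\pi$ that maximizes $\sum_lw_l(W_{\pi(l)})$, and give $W_{\pi(i)}$ to agent $i$. Give the remainder $Y=H\setminus\bigcup_zW_z$ to an agent who maximizes $w_i(Y)$. Let $B_1,\dots,B_k$ be the resulting partition of $H$.

\begin{claim}\label{claim:prices}
Step 4 fails with probability at most $1/10$. If it does not fail, there are subsidies $p_1,\dots,p_k\in[0,1/(2k)]$ such that
\begin{equation}\label{eq:prices}
w_i(B_i)+p_i\ \ge\ w_i(B_j)+p_j+Kh_{ij}\qquad\text{for all }i,j .
\end{equation}
\end{claim}

\begin{proof}
The $w_i$ and $h_{ij}$ were fixed before Step 4. Fix $z$ and a pair $i,j$ with $h_{ij}>0$. The difference $\Opt(z,i)-\Opt(z,j)$ equals $f_{ij}(W_z)$ plus a term that depends only on the pieces $W_{z'}$ with $z'\ne z$. By \eqref{eq:evidence}, group $z$ contains $s$ cells with $|f_{ij}(C)|\ge h_{ij}/k$. Condition on the random choices for all other cells. The values forbidden by \eqref{eq:isolation} are covered by $2k^2K$ half-open intervals of length $h_{ij}/k$. By Fact~\ref{fact:lo} they have probability at most $2k^2K/\sqrt s$. There are at most $k^3/2$ choices of $z$ and $\{i,j\}$, so the failure probability is at most $k^5K/\sqrt s=1/10$.

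Now assume \eqref{eq:isolation}. Give each arc $(i,j)$ of the complete digraph on $S$ the weight $e_{ij}=w_i(B_j)-w_i(B_i)$. The weight of a directed cycle is the change in total value when each agent on it takes the next agent's bundle. Moving $Y$ cannot increase the total. For each arc $(i,j)$ of the cycle, the new assignment gives $W_{\pi(j)}$ to $i$. Since $\Opt(\pi(j),j)$ is the overall maximum, \eqref{eq:isolation} shows that the total value of the pieces $W_z$ falls by at least $kKh_{ij}$. A cycle has at most $k$ arcs. Hence no cycle has positive weight under the modified weights $e_{ij}+Kh_{ij}$.

Let $p_i$ be the largest modified weight of a walk starting at $i$, where the empty walk is allowed. Then $p_i\ge0$ and $p_i\ge e_{ij}+Kh_{ij}+p_j$, which is \eqref{eq:prices}. Each arc has modified weight at most $w_i(H)+Kh\le4k^2s/N\le1/(2k^2)$. The maximum defining $p_i$ is attained on a simple path, so $p_i\le1/(2k)$.
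\end{proof}

\subsection{Paying with the light blocks}

We use the following subroutine twice.

\paragraph{$\Split(X;\alpha_1,\dots,\alpha_r;a)$.} Here $X$ is a union of light blocks, $a$ is an agent, $r\le k$, and the $\alpha_l\ge0$ sum to one. Consider the polytope of nonnegative numbers $y_{lb}$, indexed by $l\in[r]$ and by the blocks $b$ of $X$, that satisfy
\[
\sum_ly_{lb}=1\quad\text{for every }b,\qquad\sum_by_{lb}\,\vec v(b)=\alpha_l\,\vec v(X)\quad\text{for every }l .
\]
It contains the point $y_{lb}=\alpha_l$. Choose a vertex, and form pieces $X_1,\dots,X_r$ as follows. If $y_{lb}=1$, put $b$ into $X_l$. Call the other blocks \emph{shared}. A shared block with $v_a(b)=0$ goes whole to $X_1$.

For every other shared block $b$, draw a uniform $\theta$. Ask $a$ for her marks at the positions $\theta+y_{1b}+\dots+y_{lb}$ modulo $1$, for all $l$ with $y_{lb}>0$. If we glue the two ends of $b$, these marks cut it into arcs worth $y_{lb}v_a(b)$ to her. Put the corresponding arc into $X_l$. Finally, record the new marks, and report failure if one of them is not tame. The subroutine takes two rounds.

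\begin{claim}\label{claim:split}
\Split\ cuts at most $rk$ blocks and makes at most $2rk$ marks. Given the past, each mark is distributed as a random mark of $a$ in its block. If the subroutine does not fail, then for all $l,i,j$,
\[
w_a(X_l)=\alpha_l\,w_a(X)\qquad\text{and}\qquad|f_{ij}(X_l)-\alpha_lf_{ij}(X)|\le\Delta h_{ij}.
\]
\end{claim}

\begin{proof}
There is one equation for each block and there are $rk$ further equations. So the number of positive coordinates of a vertex exceeds the number of blocks by at most $rk$. Hence at most $rk$ blocks are shared, and they carry at most $2rk$ positive coordinates. Each position is uniform because $\theta$ is. The equality holds by construction.

An arc between tame points is a difference of two prefixes $b[x]$, or the complement of such a difference in $b$. It therefore satisfies $|f_{ij}|\le3\Gamma h_{ij}$. So each shared block contributes to $f_{ij}(X_l)$ an amount within $4\Gamma h_{ij}$ of $y_{lb}f_{ij}(b)$. The other blocks contribute exactly $y_{lb}f_{ij}(b)$. Since $\sum_by_{lb}f_{ij}(b)=\alpha_lf_{ij}(X)$, the total error is at most $4k^2\Gamma h_{ij}=\Delta h_{ij}$.
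\end{proof}

\paragraph{Step 5 (rounds 5 and 6).} Put $\alpha_l=p_l+(1-\sum_ip_i)/k$. These numbers sum to one and are at least $1/(2k)$. Let $M_1,\dots,M_k$ be the output of $\Split(L;\alpha_1,\dots,\alpha_k;1)$. Since $f_{ij}(L)=0$ and $w_1(M_l)=\alpha_l$, Claim~\ref{claim:split} gives
\begin{equation}\label{eq:first}
|f_{ij}(M_l)|\le\Delta h_{ij}\qquad\text{and}\qquad|w_l(M_l)-\alpha_l|\le\Delta h .
\end{equation}

The second error is still too large for a pair with $h_{ij}$ much smaller than $h$. The last step removes it, by letting every agent trim her own payment to an exact value.

\paragraph{Step 6 (rounds 7 and 8).} Let $U_l$ be the union of the uncut blocks in $M_l$, and let
\[
t_l=w_l(M_l)-(\alpha_l-\Delta h).
\]
By \eqref{eq:first} we have $t_l\ge0$. We also have $t_l<w_l(U_l)$, because
\[
w_l(M_l\setminus U_l)\le\frac{2k^2}{N}<\frac1{2k}-\frac{2\Delta}{N}\le\alpha_l-\Delta h .
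\]
Put $\mu_l=t_l/w_l(U_l)$. Run $\Split(U_l;\mu_l,1-\mu_l;l)$ for all $l$ simultaneously, and let $Z_l$ be the first of its two pieces. Set $M'_l=M_l\setminus Z_l$. The output is the partial allocation $A_l=B_l\cup M'_l$, with residue $Z=\bigcup_lZ_l$.

\begin{proof}[Proof of Lemma~\ref{lem:separate}]
Steps 5 and 6 make at most $2k^2+k\cdot4k=6k^2$ marks. If the conclusion of Claim~\ref{claim:tame} holds, these steps fail with probability at most $6k^2\gamma=1/10$. Together with Claims~\ref{claim:tame} and~\ref{claim:prices}, this bounds the failure probability by $3/10$. The number of queries is $O(k^3Nm)$, which is $O(k^{41})$ for $\eps=1$.

Suppose that there is no failure. The set $M_l\setminus U_l$ consists of at most $k^2$ arcs between tame points. So \eqref{eq:first} gives $|f_{ij}(U_l)|\le2\Delta h_{ij}$, and Claim~\ref{claim:split} then gives $|f_{ij}(Z_l)|\le3\Delta h_{ij}$. Therefore
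\begin{equation}\label{eq:second}
w_l(M'_l)=\alpha_l-\Delta h\qquad\text{and}\qquad|f_{ij}(M'_l)|\le4\Delta h_{ij}.
\end{equation}
Note that $w_i(M'_j)=w_j(M'_j)+f_{ij}(M'_j)$ and $\alpha_i-\alpha_j=p_i-p_j$. By \eqref{eq:prices} and \eqref{eq:second},
\begin{equation}\label{eq:margin}
\begin{split}
w_i(A_i)-w_i(A_j)&=w_i(B_i)-w_i(B_j)+p_i-p_j-f_{ij}(M'_j)\\
&\ge(K-4\Delta)h_{ij}\ \ge\ 5k^2\Delta h_{ij}.
\end{split}
\end{equation}
In particular the allocation is envy-free, also for pairs with $h_{ij}=0$. For the residue,
\begin{equation}\label{eq:residue}
w_i(Z)=1-\sum_lw_i(M'_l)=k\Delta h-\sum_lf_{il}(M'_l)\le5k\Delta h .
\end{equation}
Hence $v_i(Z)\le w_i(Z)\le10k\Delta/N\le\eps$, which proves (i).

By \eqref{eq:margin} and \eqref{eq:residue}, agents $i$ and $j$ dominate each other whenever $h_{ij}\ge h/k$. If $h=0$, any two camps will do. Otherwise, link $i$ and $j$ when $h_{ij}<h/k$. By the triangle inequality, a pair that attains $h$ is not joined by a path of links. Take one component of the link graph as the first camp and all other agents as the second. This proves (ii).
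\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:waste}]
Repeat $\Separate([n],[0,1],\eps)$ until it succeeds. The expected number of rounds is at most $8\cdot10/7<12$.
\end{proof}

\section{Local Envy-freeness on Arbitrary Graphs}\label{sec:graphs}

The protocol of Theorem~\ref{thm:upper} is $\Divide([n],[0,1])$. In the recursive procedure below, $S$ is a connected set of agents and the endpoints of $R$ are recorded for $S$.

\begin{center}
\fbox{\begin{minipage}{0.94\linewidth}
$\Divide(S,R)$
\begin{enumerate}[itemsep=2pt,topsep=3pt]
\item Let $S^+=\{i\in S:v_i(R)>0\}$. If $|S|=1$ or $S^+=\emptyset$, give $R$ to any agent of $S$ and stop.
\item If $S^+\ne S$, choose a component $T$ of $G[S^+]$, run $\Divide(T,R)$, and stop.
\item Repeat $\Separate(S,R,1)$ until it succeeds. Give the agents their bundles, and let $Z$ be the residue.
\item Among the components of the subgraphs of $G$ induced by the two camps, choose a component $T$ with the smallest value of $\rho(T)$.
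\item Run $\Divide(T,Z)$, and add its bundles to those that the agents of $T$ already hold.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We show by induction on $|S|$ that $\Divide(S,R)$ returns a complete allocation of $R$ that is locally envy-free on $G[S]$. Line 1 is clear. In line 2, every neighbor of $T$ in $S\setminus T$ values $R$ at zero, so she envies nobody.

For lines 3--5, consider adjacent agents $i,j\in S$. The allocation of line 3 is envy-free. If $j\notin T$, the bundle of $j$ does not change afterwards and that of $i$ can only grow. If $i,j\in T$, then $i$ does not envy $j$ in either of the two allocations that we add together. If $i\notin T$ and $j\in T$, the two agents are in different camps, because $T$ is a component of its camp. So $i$ dominates $j$, and $j$ receives only a part of $Z$ in addition. In every case $i$ does not envy $j$.

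Line 4 chooses among at least two disjoint connected subsets of $S$. By Definition~\ref{def:rho}, $\rho(T)\le\rho(S)-1$. Line 2 uses no queries and does not increase $\rho$. Thus line 3 is reached at most $\rho(G)$ times. Each time it takes fewer than $12$ rounds and $O(n^{41})$ queries in expectation.
\end{proof}

\paragraph{Chores.} Say that $i$ dominates $j$ if $v_i(A_j)-v_i(A_i)\ge v_i(Z)$. In Step 4, replace every maximization by a minimization, and put $e_{ij}=w_i(B_i)-w_i(B_j)$. The proof of Claim~\ref{claim:prices} then gives $p_i\in[0,1/(2k)]$ with
\[
w_i(B_j)-p_j\ge w_i(B_i)-p_i+Kh_{ij}.
\]
In Step 5 use $\alpha_l=-p_l+(1+\sum_ip_i)/k$, which is again at least $1/(2k)$. The same computation gives $w_i(A_j)-w_i(A_i)\ge5k^2\Delta h_{ij}$, and \eqref{eq:residue} is unchanged. So Lemma~\ref{lem:separate} and Theorem~\ref{thm:waste} hold for chores.

In \Divide, if some agent of $S$ has zero cost for $R$, give $R$ to her and stop. The only new case in the proof is an agent of $T$ who has a neighbor in $S\setminus T$. She dominates that neighbor, so she can accept any part of $Z$. Hence Theorem~\ref{thm:upper} holds for chores too.

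\section{A Lower Bound on the Number of Rounds}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. Put $r=\rho(G)$. We may assume that $r\ge3$. It suffices to treat deterministic protocols, since we can fix the random choices and then average over them.

\paragraph{Overview of the argument.} We build a hierarchy of $r$ levels of groups. In a locally envy-free allocation, every group must divide its total share almost evenly. We show that the points first seen in a given round are then useless as borders between groups. More precisely, if the borders at level $\ell+2$ are approximately known after round $t$, those at level $\ell$ were already approximately known after round $t-1$. A protocol with too few rounds would have to know some borders before asking any question.

\subsection{The hard distribution}

By Definition~\ref{def:rho} and the remarks after it, there are connected sets $V_u$, indexed by the binary words $u$ of length at most $r$, such that $V_\emptyset=[n]$ and, for $|u|<r$, the set $V_u$ is the disjoint union of $V_{u0}$ and $V_{u1}$.

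Let $\Lambda$ be an integer that is sufficiently large in terms of $n,Q,\beta$, and put $\delta_\ell=\Lambda^{-\ell}$. For each word $u$ of length $\ell\in[r]$, define a random function $g_u$ on $[0,1]$ as follows. Its \emph{knots} are the multiples of $\delta_\ell$, and it is linear between consecutive knots. It vanishes at $0$ and $1$. Its values at the other knots are uniform in $[0,\delta_\ell/(2r)]$. All these values, for all words, are independent. Let
\[
F_u(x)=x+\sum_{u'\text{ a nonempty prefix of }u}g_{u'}(x).
\]
Each $g_u$ has slope at most $1/(2r)$ in absolute value. So $F_u$ is a distribution function with a piecewise constant density in $[1/2,3/2]$. We also write $F_u(X)$ for the corresponding measure of a piece $X$.

For $|u|=r$, every agent $i\in V_u$ has the distribution function $F_i=F_u$. For any word $u$ of length $\ell<r$ and any $i\in V_u$, we then have
\begin{equation}\label{eq:close}
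0\le F_i(x)-F_u(x)\le\delta_{\ell+1}/2\qquad\text{for all }x .
\end{equation}

\paragraph{A normal form for protocols.} Stop the protocol as soon as it would exceed the limits in the theorem. Each of its rounds can be simulated by two rounds in which every query is either an evaluation $F_i(x)$ or a cut $F_i^{-1}(\tau)$. Add a last round that evaluates the endpoints of the output. Padding with empty rounds, we obtain a protocol with exactly $t^*$ rounds, where $2t^*<r$, and with at most $2Q$ queries.

Let $P_t$ consist of $0$, $1$, and all points evaluated or returned in the first $t$ rounds. Then $|P_t|\le q:=2Q+2$. Let $P_t^u$ be the set of points returned in round $t$ by \emph{cut} queries to agents of $V_u$.

\paragraph{Balance.} Suppose that the output $A$ is complete and locally envy-free, and let $|u|=\ell<r$. Each bundle has at most $q$ intervals. By \eqref{eq:close}, every agent of $V_u$ values each bundle within $q\delta_{\ell+1}/2$ of its $F_u$-measure. Two adjacent agents $i,j\in V_u$ do not envy each other, so $|F_u(A_i)-F_u(A_j)|\le q\delta_{\ell+1}$. As $V_u$ is connected,
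\begin{equation}\label{eq:balance}
|F_u(A_i)-F_u(A_j)|\le nq\,\delta_{\ell+1}\qquad\text{for all }i,j\in V_u .
\end{equation}
This is our only use of envy-freeness, and it is equally valid for chores.

\subsection{New points have unpredictable values}

A point \emph{exposes} the knots of $g_u$ that lie within distance $\delta_{|u|}$ of it. We use the following principle. Fix a word $u$ and a round $t$. Condition on all functions $g_{u'}$ with $u'\ne u$, and on the knots of $g_u$ exposed by $P_{t-1}$ together with the values there. This determines the first $t-1$ rounds and the queries of round $t$. The values at the other interior knots of $g_u$ remain independent and uniform.

Indeed, each $F_i$ is strictly increasing, so the answer $x$ to a cut query is characterized by the equation $F_i(x)=\tau$. This equation involves only knots exposed by $x$. Changing the values at unexposed knots therefore changes neither the answers nor the set of exposed knots.

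The same reasoning applies if we also condition on the knots exposed by $P_t^u$. In that case all of $P_t$ is determined, because cuts by agents outside $V_u$ do not involve $g_u$.

In the next two claims, the constants in $O(\cdot)$ depend only on $n$ and $q$. The first claim says that two different groups cannot aim their cuts at the same new place.

\begin{claim}\label{claim:collision}
With probability $1-O(1/\Lambda)$, the following holds for all rounds $t$ and all distinct words $u,u'$ of the same length $\ell$. If $x\in P_t^u$ and $x'\in P_t^{u'}$ satisfy $|x-x'|\le4q\delta_{\ell+1}$, then $x'$ is within distance $2\delta_\ell$ of $P_{t-1}$.
\end{claim}

\begin{proof}
Fix $t,u,u'$, and condition as above on the knots of $g_u$ exposed by $P_{t-1}$. Consider a cut query $F_i^{-1}(\tau)$ with $i\in V_u$ and answer $x$, and a cut query to $V_{u'}$ with answer $x'$, both in round $t$. The point $x'$ is determined by the conditioning. Suppose that it is farther than $2\delta_\ell$ from $P_{t-1}$.

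Then the knot of $g_u$ nearest to $x'$ is interior and unexposed. Its value is uniform on an interval of length $\delta_\ell/(2r)$, and it enters $F_i(x')$ with coefficient at least $1/2$. The event $|x-x'|\le4q\delta_{\ell+1}$ implies $|F_i(x')-\tau|\le6q\delta_{\ell+1}$. So it has probability $O(\delta_{\ell+1}/\delta_\ell)=O(1/\Lambda)$. A union bound over the rounds, words and pairs of queries completes the proof.
\end{proof}

Split $P_t$ at all gaps longer than $4\delta_\ell$, and call the resulting sets of points \emph{$\ell$-clusters}. The convex hulls of the $\ell$-clusters have total length at most $4q\delta_\ell$. A cluster that contains neither $0$ nor $1$ has a long gap on each side.

For a word $u$ with $1\le|u|<r$, a \emph{$u$-weighting} of $P_t$ is a function $\chi$ on $[0,1]$ that is constant between consecutive points of $P_t$ and takes values in
\[
\bigl\{\,1/|V_{u0}|,\ -1/|V_{u1}|,\ 0\,\bigr\}.
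\]
It describes a proposal to give some intervals to $V_{u0}$ and others to $V_{u1}$. The integral $\int\chi\,dF_u$ is the difference between the average shares in the two subgroups. The second claim says that a balanced proposal cannot have a border at a new place, unless the group itself has just cut there.

\begin{claim}\label{claim:jump}
With probability $1-O(1/\Lambda)$, the following holds for all rounds $t$ and all words $u$ of length $\ell$ with $1\le\ell<r$. Let $\chi$ be a $u$-weighting of $P_t$ with $|\int\chi\,dF_u|\le13nq\,\delta_{\ell+1}$. If an $\ell$-cluster of $P_t$ contains no point of $P_{t-1}\cup P_t^u$, then $\chi$ takes the same value on the gaps on its two sides.
\end{claim}

\begin{proof}
Fix $t$ and $u$, and condition on the other functions and on the knots of $g_u$ exposed by $P_{t-1}\cup P_t^u$. This determines $P_t$. Fix a cluster that avoids $P_{t-1}\cup P_t^u$, and a weighting $\chi$ that takes different values on its two sides. These two values differ by at least $1/n$.

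Consider the knots of $g_u$ within distance $2\delta_\ell$ of the convex hull of the cluster. There are at most $5q$ of them, and all are interior and unexposed. The integral $\int\chi\,dF_u$ is an affine function of their values. Raising all these values by the same amount $\eta$ adds a trapezoid to $F_u$, which rises inside the left gap and falls inside the right gap. This changes the integral by at least $\eta/n$ in absolute value. So one of the knots has a coefficient of absolute value at least $1/(5qn)$.

The value at this knot is uniform on an interval of length $\delta_\ell/(2r)$. Hence $|\int\chi\,dF_u|\le13nq\,\delta_{\ell+1}$ has probability $O(1/\Lambda)$. Take a union bound over the at most $3^q$ weightings, the at most $q$ clusters, the rounds and the words.
\end{proof}

\subsection{Removing one round}

Choose $\Lambda$ so large that the conclusions of Claims~\ref{claim:collision} and~\ref{claim:jump} both hold with probability at least $1-\beta$, and so that $\Lambda>10n^2q$. Assume that both conclusions hold and that the output $A$ is complete and locally envy-free. We derive a contradiction.

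The \emph{true label} of a point at level $\ell$ is the word $u$ of length $\ell$ such that the owner of the point belongs to $V_u$. Say that level $\ell$ is \emph{settled at time $t$} if the intervals between consecutive points of $P_t$ can be labeled by words of length $\ell$, in a way that agrees with the true labels outside a set of length at most $8q\delta_\ell$.

\begin{lemma}\label{lem:step}
Let $t\ge1$ and $1\le\ell\le r-2$. If level $\ell+2$ is settled at time $t$, then level $\ell$ is settled at time $t-1$.
\end{lemma}

\begin{proof}
Take a labeling that settles level $\ell+2$ at time $t$. For a word $z$ of length $\ell+1$, let $\chi_z$ equal $1/|V_{z0}|$ on intervals labeled $z0$, equal $-1/|V_{z1}|$ on intervals labeled $z1$, and vanish elsewhere. If we used the true labels instead, \eqref{eq:balance} would bound $|\int\chi_z\,dF_z|$ by $nq\delta_{\ell+2}$. The wrong labels change $\chi_z$ by at most $2$ on a set of length at most $8q\delta_{\ell+2}$, and the density is at most $3/2$. Therefore
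\[
\Bigl|\int\chi_z\,dF_z\Bigr|\le(nq+24q)\,\delta_{\ell+2}\le13nq\,\delta_{\ell+2},
\]
and Claim~\ref{claim:jump} applies to every $\chi_z$.

Call an $(\ell+1)$-cluster of $P_t$ a \emph{border} if it has gaps on both sides and their labels have different prefixes $u\ne u'$ of length $\ell$. We show that every border has a point within distance $2\delta_\ell$ of $P_{t-1}$. This is clear if it contains a point of $P_{t-1}$, so suppose that it does not.

Let $z$ be the prefix of length $\ell+1$ of the label on the left. Then $\chi_z$ is nonzero on the left of the cluster and zero on its right. By Claim~\ref{claim:jump}, the cluster contains a point of $P_t^z\subseteq P_t^u$. By symmetry it contains a point of $P_t^{u'}$. These two points are within $4q\delta_{\ell+1}$ of each other. By Claim~\ref{claim:collision}, the second is within $2\delta_\ell$ of $P_{t-1}$, as required.

Since $4q\delta_{\ell+1}\le\delta_\ell$, the convex hull of every border lies within distance $3\delta_\ell$ of $P_{t-1}$. Now take an interval between consecutive points of $P_{t-1}$, and delete the points within distance $3\delta_\ell$ of its ends. What remains is an interval, possibly empty, that meets no border. So all the long gaps that it meets have labels with the same prefix of length $\ell$. Label the original interval by this prefix, or arbitrarily if there is no such gap.

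The new labeling can be wrong only within $3\delta_\ell$ of $P_{t-1}$, inside the hull of a cluster, or where the old labeling was wrong. The total length of these places is at most
\[
6q\delta_\ell+4q\delta_{\ell+1}+8q\delta_{\ell+2}\le8q\delta_\ell .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The endpoints of $A$ belong to $P_{t^*}$, so level $r$ is settled at time $t^*$. Applying Lemma~\ref{lem:step} $t^*$ times shows that level $\ell=r-2t^*\ge1$ is settled at time $0$. Since $P_0=\{0,1\}$, a single group $V_u$ with $|u|=\ell$ owns all of the cake except for a set of length at most $8q/\Lambda$.

Some agent lies outside $V_u$. By \eqref{eq:balance} for the empty word, her bundle has length at least $1/n-nq/\Lambda$. This exceeds $8q/\Lambda$, a contradiction. So the protocol can succeed only when the conclusion of Claim~\ref{claim:collision} or Claim~\ref{claim:jump} fails, which has probability at most $\beta$.
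\end{proof}

\section{Round Complexity of Special Graph Structures}\label{sec:special}

\begin{lemma}\label{lem:rho}
Let $G$ be connected, and suppose that a longest path in $G$ has $p$ vertices. Then
\[
\lfloor\log_2p\rfloor\le\rho(G)\le\min\{\lfloor\log_2n\rfloor,\ p-1\}.
\]
If $G$ is a rooted tree of depth $d$, then $\rho(G)\le d$. For the complete bipartite graph $K_{a,b}$ with $a\le b$, we have $\rho(K_{a,b})=1+\lfloor\log_2a\rfloor$.
\end{lemma}

\begin{proof}
Repeatedly halving a path gives the lower bound. If $\rho(G)=r$, then $G$ contains $2^r$ disjoint nonempty sets, so $r\le\log_2n$. It also contains $2^{r-1}$ disjoint edges. For $K_{a,b}$ this gives $2^{r-1}\le a$, and a path on $2a$ vertices gives the matching lower bound.

Finally, consider a depth-first search tree of $G$ of depth $d$, so that $d\le p-1$. Every edge of $G$ joins a vertex to one of its ancestors. Of any two disjoint connected sets, one misses the root, and it therefore lies in the subtree of a single child of the root. Induction on $d$ and the monotonicity of $\rho$ give $\rho(G)\le d$. A rooted tree is its own depth-first search tree.
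\end{proof}

Together with Theorems~\ref{thm:upper} and~\ref{thm:lower}, this covers the graph classes proposed in \cite{GHMR22}.

\begin{corollary}
The optimal expected number of rounds of a bounded protocol is
\begin{enumerate}[nosep]
\item $\Theta(\log n)$ on paths, cycles, and all other graphs with a Hamiltonian path;
\item $O(d)$ on trees of depth $d$;
\item $\Theta(1+\log a)$ on $K_{a,b}$ with $a\le b$.
\end{enumerate}
It is bounded by a constant on a class of connected graphs if and only if the paths in these graphs have bounded length. In particular, it is not bounded by any function of the treewidth. All the upper bounds are achieved with polynomially many expected queries.
\end{corollary}

\section{Discussion and Future Directions}

Exact envy-freeness needs far less interaction than earlier protocols suggest, but it cannot be reached in a constant number of rounds. The obstacle is a hierarchy of ever finer disagreements, and the graph matters only through the depth of the hierarchies that it can hold. Three questions remain.

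\begin{enumerate}
\item How many rounds does a \emph{deterministic} bounded protocol need? Theorem~\ref{thm:lower} applies to such protocols. Our upper bound, however, uses randomness to ensure that new cuts reveal little new disagreement.
\item Can $O(\log n)$ rounds be combined with a small query exponent? Even with unlimited rounds, the gap between $\Omega(n^2)$ and the upper bounds cited above is not addressed here.
\item Is there a graph parameter that determines the number of queries, as the splitting depth determines the number of rounds?
\end{enumerate}

\end{document}
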